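\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{Cancellation of pseudo-holomorphic curves on Calabi-Yau three-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Whitney trick for pseudo-holomorphic curves of any genus in a symplectic Calabi-Yau three-fold, closed or with boundary on a Lagrangian of Maslov index zero. Two curves of opposite sign joined by a family of disjoint symplectic surfaces can be removed by changing the tame almost complex structure.

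For a simply connected three-fold it follows that the closed Gromov-Witten invariants are the only obstruction to removing all curves below a given area. In a primitive class, the absolute value of the Gopakumar-Vafa invariant is the least number of curves of a generic tame structure.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed symplectic Calabi-Yau three-fold $(M,\omega)$ and a Lagrangian $L\subset M$ of Maslov index zero, possibly empty. The Gromov-Witten invariants of $(M,L)$ are built from signed counts of pseudo-holomorphic curves. A non-zero invariant forces curves to exist for every almost complex structure $J$ tamed by $\omega$. This paper is about the converse. If two curves cancel in the count, can they be made to disappear?

Much is known about the counts. Iacovino \cite{Ia} observed that the number of bordered curves, which varies with $J$, should be corrected by linking numbers of their boundaries. Related invariants are due to Fukaya \cite{Fu} and to Ekholm and Shende \cite{ES}. For closed curves and generic $J$, the embedded curves are super-rigid by Wendl \cite{We} and finite in number in each class by Doan and Walpuski \cite{DW}. In a primitive class their signed number is the Gopakumar-Vafa invariant $n_{g,\beta}$, by Zinger \cite{Zi}.

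Closest to our question are the bifurcation analysis of Taubes \cite{Ta} and of Bai and Swaminathan \cite{BS}, and the deformation arguments of Ionel and Parker \cite{IP} and Pardon \cite{Pd}. These works compare contributions of curves to an invariant. They do not produce a $J$ with fewer curves. Welschinger \cite{Wl} proved by neck stretching that his lower bounds are attained in certain real four-manifolds. We know of no earlier general cancellation result.

We prove that two curves of opposite sign can be removed whenever they are the ends of an embedded cylinder, foliated by symplectic surfaces, that misses the other curves (Theorem \ref{whitney}). It follows that for every $E$ there is a tame $J$ with only finitely many curves of area at most $E$, of all topological types together. They are embedded, disjoint and super-rigid, and no two of them can be cancelled in this way (Theorem \ref{minimal}).

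For closed curves the cylinder exists as soon as the two curves are homotopic. When $M$ is simply connected this answers the question (Theorem \ref{sharp}). There is a tame $J$ with no curve of area at most $E$ if and only if the Gromov-Witten invariants vanish up to area $E$. In general there is a $J$ with exactly $|n_{g,\beta}|$ curves of genus $g$ in each primitive class $\beta$ of area at most $E$. If the genus zero invariants are non-negative, they count rational curves exactly in all these classes and in the non-primitive ones as well.

The results have limits. The structure $J$ is tame, we do not make it compatible, and it depends on $E$. For bordered curves, knotting and linking of the boundaries can obstruct the cylinder. We do not prove that the open invariants of \cite{Ia} are complete.

Let us describe the idea. We make every leaf of the cylinder $W$ holomorphic, so that the two curves become the ends of an interval of curves, and then perturb the interval away. This is a large change of $J$ in a thin neighborhood of $W$, and the difficulty is to create no other curve. In the thin limit a new curve would consist of a piece of a leaf and a holomorphic surface with boundary on $W$. We arrange that $J$ is integrable near most of $W$ and that $W$ is real analytic there. The boundary of the piece is then a real analytic curve, by reflection. We also arrange that the leaves contain no analytic arc. Hence the piece is empty or is a whole leaf.

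The use of currents and of fiberwise rescaling follows \cite{DW}. The reflection argument goes back to Alexander \cite{Al}, and the test form in Lemma \ref{slow} is the one used by Duval \cite{Du}. The operator in Section 4 is a variant of those in \cite{LP} and \cite{IP}.

Section two studies limits of curves when $J$ is changed near a submanifold. In section three we show that the germ of $J$ along a curve can be prescribed, subject only to its sign. Section four describes the model near $W$, and section five proves the cancellation theorem. In section six we iterate it. In section seven we compare with the Gopakumar-Vafa invariants.

\section{Limits of curves}

Throughout, $M$ is closed of dimension six, and $L$ is closed, oriented and spin. We \emph{assume that the Maslov index vanishes on $H_2(M,L)$}. For $L=\emptyset$ this means that $c_1$ vanishes on $H_2(M)$.

Let $\sigma$ be multiplication by $-1$ in the fibers of a Weinstein neighborhood of $L$. Denote by $\J$ the set of smooth $\omega$-tame almost complex structures with $\sigma^*J=-J$ near $L$. \emph{Metrics, tubular neighborhoods, cutoff functions and homotopies are always chosen $\sigma$-equivariant near $L$.}

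\begin{definition}
A $J$-curve is the image of a $J$-holomorphic map $u:(S,\partial S)\to(M,L)$ from a compact connected surface, such that $u$ is injective outside a finite set and $u^{-1}(L)\setminus\partial S$ is finite. It is embedded if $u$ is an embedding and $u^{-1}(L)=\partial S$.

We denote by $\M(J,E)$ the set of $J$-curves $C$ of area $\omega(C)\le E$. We call $J$ $E$-finite if this is a finite set of pairwise disjoint curves.
\end{definition}

\subsection{Currents}

We use two facts on an integer rectifiable current $T$ from \cite{Fe}. At almost every point of a submanifold $Z$, the tangent plane $\vec T$ is tangent to $Z$. If $\partial T$ is supported in the fixed set of a smooth involution $\sigma$, then the \emph{double} $T-\sigma_*T$ is closed. Indeed, the push-forward of the flat chain $\partial T$ depends only on the restriction of $\sigma$ to its support \cite[4.1.15]{Fe}.

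An oriented surface defines a measure on the bundle of oriented two-planes, by pushing its area forward under the Gauss map.

\begin{lemma}\label{limit}
Let $J_n\in\J$ take values in a fixed compact set of tame complex structures, and let $\Sigma_n\in\M(J_n,E)$. After passing to a subsequence, the currents $\Sigma_n$ converge to a current $T$, their measures converge to a measure $V$, and the following hold.
\begin{itemize}
\item[(a)] $T$ is integer rectifiable, $\partial T$ is supported in $L$, and $T(\omega)\le E$. The projection of $V$ to $M$ is comparable with the mass measure of $T$, and gives no mass to $L$. Almost everywhere $\vec T$ is a positive multiple of the $V$-average of the planes at that point, and $\omega(\vec T)>0$.
\item[(b)] $\Sigma_n$ converges to the support of $T$ in the Hausdorff distance.
\end{itemize}
Moreover:
\begin{itemize}
\item[(c)] Let $J\in\J$. An integer rectifiable current of finite mass, with boundary in $L$, whose oriented tangent planes are $J$-complex lines, is a finite sum of $J$-curves.
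\end{itemize}
\end{lemma}

\begin{proof}
There is $c>0$ such that $\omega\ge c$ on all the unit tangent planes of the $\Sigma_n$, so the masses are bounded. Near $L$ we replace $\Sigma_n$ by its double, which satisfies the same inequality. The Federer-Fleming theorem gives an integer rectifiable limit. The inequality passes to the limit, and bounds the projection of $V$ by $c^{-1}T\llcorner\omega$. The tangent planes of the limit are symplectic, so it has no mass on $L$. This proves (a).

Let $a(\rho)$ be the area of $\Sigma_n$, or of its double, in a small ball of radius $\rho$ centered on it. The inequality $\omega\ge c$, the theorem of Stokes and the isoperimetric inequality give $a\le c_1(a')^2$. Hence $a(\rho)\ge c_2\rho^2$ uniformly in $n$, and (b) follows from (a).

A closed current as in (c) is semicalibrated. By \cite{DSS} it is locally a finite sum of images of holomorphic discs; see \cite{DW} for this formulation. We apply this to the current away from $L$, and to its double near $L$. On the normalization of the double, $\sigma$ induces an anti-holomorphic involution. The preimage of $L$ is the fixed one-manifold together with a discrete set. Cutting along the fixed set gives (c).
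\end{proof}

The lemma also applies to curves that stay in a compact subset of an open manifold. By (c), the image of any non-constant holomorphic map is a union of curves.

We will often use the following consequence. If $J_n\to J$ uniformly, and $J_n=J$ on a fixed neighborhood of the curves of $\M(J,E)$, then
\begin{equation}\label{stable}
\M(J_n,E)=\M(J,E)\qquad\text{for large } n .
\end{equation}

\subsection{Slow changes}\label{slowsec}

Let $Z\subset M$ be a submanifold, not necessarily closed, and let $r$ be the fiber norm in a tubular neighborhood. Let $J_\tau\in\J$, $\tau\in[0,1]$, be a smooth path that is constant outside a compact subset of this neighborhood. Choose smooth functions $\tau_n:[0,\infty)\to[0,1]$ with
$$\tau_n=1\text{ near }0,\qquad \tau_n=0\text{ on }[1/n,\infty),\qquad r|\tau_n'(r)|\le 1/n ,$$
and put $J^{[n]}(x)=J_{\tau_n(r(x))}(x)$. This structure equals $J_1$ near $Z$.

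\begin{lemma}\label{slow}
Let $V$ be a limit of curves $\Sigma_n\in\M(J^{[n]},E)$. Then $V$-almost every plane at a point $x\notin Z$ is $J_0$-complex. Almost every plane at a point $x\in Z$ is $J_\tau$-complex for some $\tau$, and is contained in $T_xZ$.
\end{lemma}

\begin{proof}
Only the last assertion needs proof. Put $\alpha_n=-d(r^2)\circ J^{[n]}$. We have $|\alpha_n|=O(r)$ and $r|\nabla J^{[n]}|=O(r+1/n)$. For a unit vector $e$ this gives
$$d\alpha_n(e,J^{[n]}e)=\nabla^2r^2(e,e)+\nabla^2r^2(J^{[n]}e,J^{[n]}e)+O(r+1/n).$$
Along $Z$ the Hessian of $r^2$ is non-negative with kernel $TZ$.

Let $\kappa\ge0$ have compact support in the tubular neighborhood, away from $L$. Let $\chi$ be a cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The integral of $d(\kappa\,\chi(r/\delta)\,\alpha_n)$ over $\Sigma_n$ is zero. The term containing $d\kappa$ is $O(\delta)$. The term containing $\chi'$ is bounded by a constant times the area in $\{\delta/2\le r\le\delta\}$, and the $V$-mass of this shell tends to zero with $\delta$. Letting $n\to\infty$ and then $\delta\to0$, we find that over $Z$ the integral of $\kappa\cdot\mathrm{dist}(\Pi,TZ)^2$ against $dV(\Pi)$ vanishes.
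\end{proof}

\section{Neighborhood of a curve}

Let $C$ be an embedded $J$-curve. Denote by $\hat C$ the open holomorphic surface obtained by adding to $C$ a thin collar in $\sigma(C)$. If $C$ is closed, $\hat C=C$. Let $\pi:N\to\hat C$ be the symplectic normal bundle, and let $N_L=N\cap TL$ along $\partial C$.

\subsection{Sign}

Let $\D$ be the contractible space of triples $(j,i,D)$, equivariant near $\partial C$. Here $j$ and $i$ are tame complex structures on $C$ and $N$, and $D$ is a real Cauchy-Riemann operator on sections over $C$ with boundary values in $N_L$. The index of $D$ is zero.

The determinant line over $\D$ has its usual orientation: the complex one if $C$ is closed, and the one given by the spin structure otherwise \cite{FOOO,So}. So an invertible $D$ has a sign, which changes when a path crosses the non-invertible operators transversely. The normal linearization of the equation of $J$-curves is an element of $\D$. If it is invertible we call $C$ \emph{regular}, and its sign is the sign of $C$.

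\begin{lemma}\label{connected}
Two invertible elements of $\D$ with the same sign are joined by a path of invertible elements.
\end{lemma}

\begin{proof}
Let $\D_k$ be the locus where the kernel has dimension $k$. Locally it is the zero set of a map to $\mathrm{Hom}(\ker D,\mathrm{coker}\,D)$. The derivative of this map along a real linear zeroth order term $a$ is $\langle a\zeta,\eta\rangle$, where $\zeta$ is in the kernel and $\eta$ in the cokernel. Fix $\zeta\ne0$ and a small interior disc. By unique continuation, the terms $a$ supported in the disc give every functional on the cokernel. So $\D_1$ is a hypersurface, and for $k\ge2$ the locus $\D_k$ is locally contained in a submanifold of codimension two.

The last statement remains true among the operators that annihilate a given section $\xi\neq0$, using only terms with $a\xi=0$. Indeed, if $\zeta=f\xi$ on an open set with $f$ real, then $\db f=0$ there, so $\zeta\in\R\xi$. Thus any other kernel element is pointwise independent of $\xi$ somewhere in the disc.

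We claim that $\D_1$ is connected. Let $D\in\D_1$ have kernel $\R\xi$. The zeros of $\xi$ are isolated. Near each zero add a small generic local solution, and cut it off where $\xi\neq0$. The new section has no zeros, because $N$ and $N_L$ have real ranks $4$ and $2$. It is annihilated by a small zeroth order perturbation of $D$. So we may assume that $\xi$ has no zeros.

Two such sections are joined by a path $\xi_t$ without interior zeros. Boundary zeros are needed to change the winding number in $N_L$. We can take them isolated in $t$, of the form $\xi_t(z)=(z,t-t_0)$ in local coordinates on a half-disc. Near them choose $D_t=\db$. Elsewhere any operator can be corrected by a zeroth order term so that $D_t\xi_t=0$. A partition of unity gives a path with $D_t\xi_t=0$ and the given ends. By the second paragraph, a generic such path lies in $\D_1$. This proves the claim.

Now join the two given elements by a generic path. Replace the part between its first and last crossing of $\D_1$ by a path in $\D_1$, and push this off to the side having the given sign.
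\end{proof}

\subsection{Rescaling}

Identify a neighborhood of $\hat C$ with a neighborhood of the zero section of $N$. Let $\delta_\rho$ be multiplication by $\rho$ in the fibers. As $\rho\to0$, the structure $\delta_\rho^*J$ converges smoothly to a structure $J^{\mathrm{lin}}$ on $N$ determined by $(j,i,D)$. The projection $\pi$ is $J^{\mathrm{lin}}$-holomorphic, and the holomorphic sections are the solutions of $D\nu=0$; see \cite{DW}.

We call $C$ \emph{$m$-rigid} if the pull-back of $D$ by every branched cover of degree at most $m$ is injective. It is \emph{super-rigid} if it is $m$-rigid for all $m$.

\begin{lemma}\label{rescale}
In Section \ref{slowsec} take $Z=\hat C$. Assume that $\hat C$ is holomorphic and $C$ is $m$-rigid for every $J_\tau$. Then no sequence of $J^{[n]}$-curves $\Sigma_n\ne C$ of area less than $(m+1)\omega(C)$ converges to $C$ in the Hausdorff distance.
\end{lemma}

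\begin{proof}
Suppose that there is such a sequence. The class of $\Sigma_n$ in the tubular neighborhood is $k[C]$ with $1\le k\le m$, and we may take $k$ constant. Let $\rho_n>0$ be the maximum of $r$ on $\Sigma_n$. We may assume that $\tau_n(\rho_n)\to\tau_*$.

For a symplectic connection $\nabla$ and a large constant $\Lambda$, the closed form
$$\Lambda\,\pi^*\omega|_{\hat C}+\tfrac12\,d\,\omega(x,\nabla x),\qquad x\in N,$$
tames all the $J_\tau^{\mathrm{lin}}$ on $\{r\le2\}$. So it tames the structures $\delta_{\rho_n}^*J^{[n]}$ uniformly for large $n$. Since $|\tau_n(\rho_nr)-\tau_n(\rho_n)|\le|\log r|/n$, these converge to $J^{\mathrm{lin}}_{\tau_*}$ locally uniformly off the zero section.

Apply Lemma \ref{limit} to the curves $\delta_{\rho_n}^{-1}\Sigma_n$, whose areas are fixed by $k$. On the zero section the limit is tangent to the zero section. Hence it is everywhere $J^{\mathrm{lin}}_{\tau_*}$-holomorphic, and one of its curves reaches $r=1$. No curve lies in a fiber, by exactness. So this curve is a branched cover of $C$ of degree at most $m$, and it defines a non-zero element of the kernel of the pulled back operator. This is a contradiction.
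\end{proof}

\begin{proposition}\label{germ}
Let $J$ be $E$-finite. Let $C\in\M(J,E)$ be embedded and regular, with $E<2\omega(C)$. Let $\tilde J$ be a tame structure defined near $C$, equivariant near $L$, for which $C$ is holomorphic and regular with the same sign. Then there is $J'\in\J$, equal to $\tilde J$ near $C$ and to $J$ outside a given neighborhood of $C$, with $\M(J',E)=\M(J,E)$.
\end{proposition}

\begin{proof}
Join $J$ to $J^{\mathrm{lin}}$ by the structures $\delta_\rho^*J$, and do the same for $\tilde J$. Along $C$ these are convex combinations of tame structures, so they are tame near $C$. Join the two linear structures using Lemma \ref{connected}. We get a path of tame germs for which $C$ is always regular. Multiplying the parameter by a cutoff function gives a path $J_\tau$ as in Lemma \ref{rescale}, with $J_0=J$. It is constant near the other curves.

Let $T$ be a limit of curves $\Sigma_n\in\M(J^{[n]},E)$. It is $J$-holomorphic off $\hat C$, and tangent to $\hat C$ on $\hat C$. Its support is connected, so it is a single curve $C'\in\M(J,E)$. If $C'\neq C$, then for large $n$ the curve $\Sigma_n$ lies where $J^{[n]}=J$, and $\Sigma_n=C'$. If $C'=C$, then $\Sigma_n=C$ by Lemma \ref{rescale}. Take $J'=J^{[n]}$ with $n$ large.
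\end{proof}

\section{The model}

Let $C$ be a compact connected Riemann surface with a conformal metric of area form $\mu$. Let $\hat C$ be obtained by adding a collar, with reflection in $\partial C$ an isometry. Let $P$ be the total space of $\C\oplus K$ over $\hat C$, where $K$ is the canonical bundle. Write its points as $(z,w,p)$ and put
$$w=s+it,\qquad r=(t^2+|p|^2)^{1/2}.$$
The reflection lifts to $P$ by conjugation. Its fixed set, where $z\in\partial C$, $t=0$ and $p$ is real on $T\partial C$, plays the role of $L$. The \emph{leaves} are the constant sections $(s,0)$, and $C_s$ denotes the part of a leaf over $C$.

A smooth fiber-preserving map $F:P\to\Lambda^{0,1}\otimes P$ defines an almost complex structure $J_F$. The projection and the fibers are holomorphic, and the holomorphic sections are the solutions of $\db\nu=F(\nu)$. The structure $J_F$ depends affinely on $F$.

\subsection{The equation}

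For a real function $v(s)$ put
$$F_v=\big(\bar p,\ \tfrac12(t+iv(s))\,\mu\big).$$
A section solves $\db\nu=F_v(\nu)$ exactly when
\begin{equation}\label{model}
p=\partial\bar w,\qquad \Delta s=v(s),\qquad \Delta t=t .
\end{equation}
Here $\Delta$ is the non-positive Laplacian. The boundary conditions are Neumann for $s$ and Dirichlet for $t$.

The real linear operator $D_0=\db-F_0$ has index zero, and its kernel consists of the leaves. By the theorem of Stokes, every $h=(h_1,h_2)$ in its image satisfies
\begin{equation}\label{coker}
\mathrm{Im}\int_C h_2=0 .
\end{equation}
From now on $v(s)=\epsilon(s^2-1)$, and norms are such that $|\mu|=1$.

\begin{lemma}\label{barrier}
For all sufficiently small $\epsilon\ne0$ the following hold.
\begin{itemize}
\item[(a)] $C_1$ and $C_{-1}$ are regular $J_{F_v}$-curves of opposite sign. Both signs change when $\epsilon$ is replaced by $-\epsilon$.
\item[(b)] Let $\nu$ be a section over $C$ with $|s|\le2$ that satisfies the boundary condition. Let $\theta:C\to[0,1]$ be continuous, and put $f=\theta\,v(s)$. If
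$$\big|D_0\nu-(0,\tfrac i2f\mu)\big|\le\tfrac14|f| ,$$
then $f=0$ and $\nu$ is a leaf.
\end{itemize}
\end{lemma}

\begin{proof}
The linearizations at $C_{\pm1}$ are $\Delta s=\lambda s$, $\Delta t=t$, with $\lambda=\pm2\epsilon$. This family is invertible for small $\lambda\ne0$. By \eqref{coker} it crosses $\D_1$ transversely at $\lambda=0$. This proves (a).

In (b) suppose that $f\neq0$. By \eqref{coker}, $f$ takes both signs, so $v(s)$ vanishes at some point of $C$. Therefore $\sup|f|\le4|\epsilon|\,\mathrm{osc}(s)$. Elliptic estimates modulo the kernel of $D_0$ give
$$\mathrm{osc}(s)\le c_0\sup|D_0\nu|\le c_0\sup|f|,$$
with $c_0$ depending only on $C$. This is impossible if $4|\epsilon|c_0<1$. Hence $f=0$ and $D_0\nu=0$.
\end{proof}

\subsection{Analytic structure}

The three-manifold $Z=\{r=0,\ |s|<1\}$ is totally real for $J_{F_v}$, since $v\ne0$ on it.

\begin{lemma}\label{analytic}
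There is $F^{\mathrm{an}}$, defined near $Z$ and equal to $F_v$ on $Z$, with the following properties. The structure $J_{F^{\mathrm{an}}}$ is integrable. In holomorphic charts $Z$ is $\R^3\subset\C^3$. No real analytic arc of $Z\setminus L$ lies in a leaf.
\end{lemma}

\begin{proof}
We first find a smooth real function $\phi$ on $\hat C$ whose restriction to every regular analytic arc in $\hat C\setminus\partial C$ fails to be analytic.

Fix a small closed coordinate disc disjoint from $\partial C$, one of its real coordinates $x$, and an integer $k$. Consider the arcs $\gamma:[0,1]\to\hat C$ in this disc with $|(x\circ\gamma)'|\ge1/k$ and $|\gamma^{(l)}|\le k^l\,l!$ for all $l\ge1$. They form a compact family. So the functions $\phi$ with $|(\phi\circ\gamma)^{(l)}|\le k^l\,l!$ for some such $\gamma$ and all $l\ge1$ form a closed set.

This set has empty interior. Given $\phi$ and $l$, add a term equal to $\lambda^{-l-1/2}\sin(\lambda x)$ on the disc, cut off equivariantly. As $\lambda\to\infty$ this term tends to zero in $C^l$. The maximum of its derivative of order $l+1$ along $\gamma$ tends to infinity, uniformly in $\gamma$. Baire's theorem now gives $\phi$.

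Let $\hat C^c$ be $\hat C$ with the conjugate complex structure. Near the diagonal of $\hat C\times\hat C^c$ choose $y(z,\tilde z)\in T^{0,1}_z\hat C$, smooth in $z$ and holomorphic in $\tilde z$. We require that in local coordinates
$$y=(\tilde z-\bar z)\,\partial_{\bar z}+O(|\tilde z-\bar z|^2).$$
Such a $y$ is obtained by a partition of unity in $z$. Map $(z,\tilde z,b)\in\hat C\times\hat C^c\times\C$ to $(z,w,p)\in P$ by
$$w=b+\phi(z)+\db\phi(y),\qquad p=-\tfrac i2\,v(w)\,\mu(y,\cdot).$$
Here $v(w)=\epsilon(w^2-1)$. This map commutes with the projection to $\hat C$ and is holomorphic on the fibers. It sends an open part of the real analytic manifold $\{\tilde z=\bar z,\ b\in\R\}$ onto $Z$. Since $v\neq0$ on $Z$, it is a diffeomorphism between neighborhoods. So it carries the product complex structure to a structure $J_{F^{\mathrm{an}}}$.

The sections with $\tilde z$ and $b$ constant are holomorphic. At a point of $Z$ they satisfy $\db w=0$ and $\db p=\frac i2v\mu$. Hence $F^{\mathrm{an}}=F_v$ on $Z$. The leaves are the graphs $b=s-\phi(z)$, so they contain no analytic arc off $L$.
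\end{proof}

\begin{lemma}\label{whole}
Let $Y\subset Z\setminus L$ be open in $Z$, and let $T$ be a closed integer rectifiable current in a neighborhood of $Y$. Assume that its oriented tangent planes are $J_{F^{\mathrm{an}}}$-complex lines off $Y$, and are tangent to the leaves on $Y$. Then $T\llcorner Y$ is locally a finite sum of leaves with constant multiplicities.
\end{lemma}

\begin{proof}
Work in a chart where $Y$ is $\R^3\subset\C^3$. Write $T=T'+T_Y$ with $T_Y=T\llcorner Y$. The boundary of $T'$ is supported in $\R^3$, so its double under conjugation is closed. The double is rectifiable and positive of type $(1,1)$. By King's theorem \cite{Ki} its support is a complex analytic curve.

Hence $\partial T_Y=-\partial T'$ is supported in a real analytic subset of $\R^3$ of dimension at most one. Outside a discrete set this subset consists of regular analytic arcs. On each arc $\gamma$, the constancy theorem \cite[4.1.31]{Fe} shows that $\partial T_Y$ is a multiple of $\gamma$.

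For every test function $f$ we have $\partial T_Y(f\,ds)=T_Y(df\wedge ds)=0$. If the multiple were not zero, $s$ would be constant on $\gamma$, contrary to Lemma \ref{analytic}. So $\partial T_Y$ is a flat one-chain with discrete support, and it vanishes \cite[4.1.20]{Fe}.

Thus $T_Y$ is locally the boundary of an integer valued function of bounded variation on $\R^3$. Since $T_Y$ is tangent to the leaves, this function depends only on $s$. It has locally finitely many jumps.
\end{proof}

\section{Cancellation}

\begin{definition}
Let $C_\pm\in\M(J,E)$ be embedded. A Whitney cylinder between them is an embedding $C\times[-1,1]\to M$, with image $W$, such that:
\begin{itemize}
\item[(a)] every leaf $C\times\{s\}$ is symplectic, and $C\times\{\pm1\}$ is $C_\pm$;
\item[(b)] $W$ meets no other curve of $\M(J,E)$;
\item[(c)] the preimage of $L$ is $\partial C\times[-1,1]$, and the map extends by reflection to an embedding of $\hat C\times[-1,1]$.
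\end{itemize}
\end{definition}

\begin{theorem}\label{whitney}
Let $J\in\J$ be $E$-finite. Let $C_\pm\in\M(J,E)$ be embedded regular curves of opposite sign, joined by a Whitney cylinder $W$. Assume that $E<2\omega(C_\pm)$. Then there is $J'\in\J$, equal to $J$ outside a given neighborhood of $W$, such that
$$\M(J',E)=\M(J,E)\setminus\{C_+,C_-\}.$$
\end{theorem}

\begin{proof}
Shrink the given neighborhood so that its closure misses the other curves. All changes of $J$ take place inside it.

\emph{Step 1: the ends.} Fix a complex structure and a metric on $\hat C$ as in Section 4. Extend the cylinder slightly in $s$. Along it choose an $\omega$-compatible complex structure $I$ on $TM$ that preserves the leaves and induces the complex structure of $\hat C$. Then
$$TM=T\hat C\oplus\C\,\partial_s\oplus Q$$
for a complex line bundle $Q$. The Maslov index is zero and $L$ is oriented, so $Q$ with its boundary condition is isomorphic to $K$. We can therefore identify a neighborhood of $W$ with an open set of $P$, so that the leaves correspond and $J_{F_0}=I$ along the cylinder.

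Choose $\epsilon$ so small that $J_{F_v}$ is tame near $W$ and Lemma \ref{barrier} holds. By part (a) of that lemma, we can choose the sign of $\epsilon$ so that $C_+$ and $C_-$ have the same signs for $J_{F_v}$ as for $J$. By Proposition \ref{germ} we may then assume that $J=J_{F_v}$ near $C_+\cup C_-$.

\emph{Step 2: the interior.} We arrange that $J=J_{F_v}$ near all of $W$, without changing $\M(J,E)$. Choose a path $J_\tau\in\J$ from $J$ to a structure equal to $J_{F_v}$ near $W$. We take it constant near all the curves of $\M(J,E)$, and outside a compact subset of a tubular neighborhood of $Z$. Let $O\Subset Z$ be an open set such that the path is constant on $Z\setminus O$.

Let $B$ be the set of $(x,\tau)\in(O\setminus L)\times[0,1]$ such that $T_xZ$ contains a $J_\tau$-complex line. This line is unique, and we call it $\ell(x,\tau)$. Containing such a line is a condition of codimension two on $J_\tau(x)$. Let $q:B\to Z$ be the projection. By the transversality theorems for jets and multijets, after a small perturbation of the path:
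\begin{itemize}
\item $B$ is a surface;
\item the points with more than one preimage under $q$ lie in a countable union of arcs;
\item the image of $dq$ differs from $\ell$ outside a countable set.
\end{itemize}
The perturbation does not alter $J_1$ near $W$, where $Z$ is already totally real. It may alter $J_0$ away from the curves, which is harmless by \eqref{stable}.

Let $T$ be a limit of curves $\Sigma_n\in\M(J^{[n]},E)$. By Lemmas \ref{limit} and \ref{slow}, the part of $T$ in $O$ is carried by $q(B)$, and its tangent plane is $\ell$ almost everywhere. The critical values of $q$ have zero area. So this tangent plane is also the image of $dq$ almost everywhere. Hence $T$ has no mass on $O$.

Everywhere else $T$ is $J_0$-holomorphic, so it is a sum of curves of $\M(J,E)$. The path is constant near these curves. It follows that $\M(J^{[n]},E)=\M(J,E)$ for large $n$. We replace $J$ by this $J^{[n]}$.

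\emph{Step 3: making the leaves holomorphic.} After shrinking the collar, $J=J_{F_v}$ on a tube
$$U=\{|s|<1+\delta_0,\ r<r_0\},\qquad\delta_0<1,$$
on which $J_{F_0}$ is also tame. Let $U'$ be a neighborhood of the other curves, disjoint from $U$. Fix a smaller extension $\hat C'\Subset\hat C$ of $C$. If $C$ is closed, $\hat C'=C$.

For small $\delta>0$ choose $F^\delta$ by interpolating between $F_v$ and $F^{\mathrm{an}}$ in a thin neighborhood of a compact subset of $Z$. We require that $F^\delta=F^{\mathrm{an}}$ near $\hat C'\times[-1+\delta,1-\delta]$, and that
\begin{equation}\label{close}
|F^\delta-F_v|\le\min\big(\delta,\tfrac14|v|\big).
\end{equation}
This is possible because $F^{\mathrm{an}}=F_v$ on $Z$. Put
$$F^{\delta,n}=F_0+(1-\kappa_n)(F^\delta-F_0),\qquad \kappa_n=\kappa(z)\,\chi(nr)\,\psi_n(s).$$
The three cutoff functions take values in $[0,1]$:
\begin{itemize}
\item $\kappa$ equals $1$ near $C$ and has compact support in $\hat C'$;
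\item $\chi$ equals $1$ near $0$ and is supported in $[0,1]$;
\item $\psi_n$ equals $1$ exactly on $|s|\le1+1/n$ and is supported in $|s|\le1+2/n$.
\end{itemize}
Extending by $J$ outside $U$, we get structures $J^\delta$ and $J^{\delta,n}$ in $\J$. They are uniformly tame by convexity.

We claim that for some small $\delta$ and large $n$, every curve of $\M(J^{\delta,n},E)$ lies in $U\cup U'$. Suppose not. For each $\delta$, let $T_\delta$ be a limit as $n\to\infty$ of curves that leave $U\cup U'$. Its support also leaves $U\cup U'$. It is $J^\delta$-holomorphic outside $\{r=0,\ |s|\le1\}$, and outside the support of $\kappa$.

The first component of $F^{\delta,n}$ is $O(r)$ uniformly in $n$. So $dz\wedge dw=O(r)$ on $J^{\delta,n}$-complex lines. Hence $dz\wedge ds$ vanishes on $\vec T_\delta$ almost everywhere on $\{r=0\}$. This means that $T_\delta$ is tangent to the leaves there.

Apply Lemma \ref{whole} on $(\hat C'\setminus\partial C)\times(-1+\delta,1-\delta)$. The multiplicities of the leaves are constant on the interior of $C$ and on each outer collar. They are zero on the outer collars, since $Z$ is totally real for $J^\delta$ and $\kappa$ has compact support. Therefore
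$$T_\delta=R_\delta+T_\delta',$$
where $R_\delta$ is zero or a leaf $C_s$, and $T'_\delta$ has no mass on $Z\cap\{|s|<1-\delta\}$. The leaves with $1-\delta\le|s|\le1$ are within $O(\delta)$ of being $J$-holomorphic. Together with \eqref{close}, this shows that the tangent planes of $T'_\delta$ are within $O(\delta)$ of $J$-complex lines.

Let $\delta\to0$, and apply Lemma \ref{limit} to a diagonal sequence of curves. The limit is $R+T'$, where $R$ is zero or a leaf of $W$. The current $T'$ is rectifiable and positive of type $(1,1)$ for $J$, so it is a sum of curves of $\M(J,E)$. Hence the support of the limit lies in $U\cup U'$. This contradiction proves the claim.

Fix such $\delta$ and $n$. The curves in $U'$ are the old ones. A curve in $U$ projects holomorphically to $\hat C$. Its degree over $C$ is one, since $E<2\omega(C_\pm)$. So it is a section $\nu$ over $C$, with
$$D_0\nu=(1-\kappa_n)(F^\delta-F_0)(\nu).$$
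By \eqref{close}, Lemma \ref{barrier}(b) applies with $\theta=1-\kappa_n$. The curves in $U$ are therefore exactly the leaves $C_s$ with $|s|\le1+1/n$.

\emph{Step 4: removing the leaves.} Near the union of these leaves, $F^{\delta,n}=F_{(1-\psi_n)v}$. The function $(1-\psi_n)v$ is either zero or has the sign of $\epsilon$. Add to it a constant $\epsilon'$ with the sign of $\epsilon$, cut off outside a neighborhood of these leaves, and call the resulting structure $J'$.

By Lemma \ref{limit}, for small $\epsilon'$ every curve of $\M(J',E)$ is an old curve in $U'$ or is close to one of these leaves. In the second case it is a section, and \eqref{coker} gives
$$\int_C\big((1-\psi_n)v+\epsilon'\big)\,\mu=0 .$$
The integrand has a strict sign, so this case does not occur.
\end{proof}

\section{Minimal almost complex structures}

We use the following transversality statement. Let $J\in\J$, and let $A$ be a closed set containing a neighborhood of $L$. There are $J'\in\J$ arbitrarily close to $J$, and equal to $J$ on $A$, such that the $J'$-curves not contained in $A$ are embedded and regular. These curves are disjoint from each other and from a given finite set of embedded curves, and the closed ones are super-rigid.

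Super-rigidity is Theorem A of \cite{We}, which holds for tame structures by Remark 1.3 there. The rest is the usual dimension count for simple curves \cite{MS,ES}.

\begin{theorem}\label{minimal}
For every $E>0$ there is an $E$-finite $J\in\J$ such that all the curves of $\M(J,E)$ are embedded and super-rigid, and no two of opposite sign are joined by a Whitney cylinder.
\end{theorem}

\begin{proof}
Any $J$ has no curves of small enough area. So it suffices to pass from $E$ to $E'=\frac32E$. Let $J$ have the stated properties for $E$.

By Lemma \ref{limit} and Lemma \ref{rescale} for a constant path, the union of $L$ and the curves of $\M(J,E)$ has a closed neighborhood $A$ containing no other curve of area at most $E'$. Perturb $J$ outside $A$ as above. By \eqref{stable}, $\M(J,E)$ does not change.

The curves of $\M(J,E')$ are now embedded and disjoint. Each is super-rigid, or is regular of area greater than $E'/2$. By Lemmas \ref{limit} and \ref{rescale} they are finite in number.

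A pair of opposite sign joined by a Whitney cylinder has area greater than $E$, by the hypothesis on $J$. Theorem \ref{whitney} removes it, and leaves $J$ unchanged near the other curves. After finitely many steps no such pair is left.

It remains to make the new bordered curves super-rigid. By Proposition \ref{germ} it is enough to find a super-rigid element of $\D$ of each sign. Identify $N$ with $\C\oplus K$ and take the operator of \eqref{model} with $v(s)=s$. On a branched cover its kernel is given by $\Delta s=\varrho s$ and $\Delta t=\varrho t$, where $\varrho\ge0$ vanishes only at the branch points. Integration by parts gives $s=t=0$, and then $p=0$.

For the other sign, conjugate by an automorphism of $(N,N_L)$ that is a generator of $\pi_1(SO(2))$ on one boundary circle and is trivial on the others. It exists because $SO(2)\to U(2)$ is null-homotopic. It reverses the orientation of the determinant line \cite{FOOO,So}.
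\end{proof}

For this $J$, every non-constant holomorphic map of area at most $E$ with connected domain has image one of the finitely many curves of $\M(J,E)$. This holds for any genus and any number of boundary components.

\section{Gopakumar-Vafa invariants}

In this section we \emph{assume that $L$ is empty}. Two embedded curves are homotopic if they have homotopic orientation preserving parametrizations by the same surface.

\begin{lemma}\label{cylinder}
Let $J$ be $E$-finite, with embedded curves. Any two distinct homotopic curves $C_\pm\in\M(J,E)$ are joined by a Whitney cylinder.
\end{lemma}

\begin{proof}
The normal bundle of $C_-$ has real rank four, so it has a nowhere zero section. Pushing along it gives a thin embedded cylinder $W_0$ with symplectic leaves, from $C_-$ to a parallel copy $C'$. It misses the other curves.

By Moser's theorem we can parametrize $C_+$ and $C'$ by homotopic maps inducing the same area form. The space of linear symplectic embeddings $\R^2\to\R^6$ is homotopy equivalent to $S^5$. So the homotopy lifts to a homotopy of symplectic bundle embeddings joining the two differentials. By Gromov's parametric $h$-principle for isosymplectic immersions \cite[3.4.2]{Gr}, \cite{EM}, the two maps are joined by a path of symplectic immersions.

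Since $2+2+1<6$, a small generic perturbation of the path consists of embeddings that miss all the curves of $\M(J,E)$ other than $C_+$. This isotopy of surfaces is induced by a Hamiltonian isotopy supported near its trace. Indeed, take Hamiltonians that vanish on the moving surface and have the required normal derivative.

The time one map $\varphi$ sends $C_+$ to $C'$ and fixes the other curves. Then $\varphi^{-1}(W_0)$ is a Whitney cylinder.
\end{proof}

So for the structure of Theorem \ref{minimal}, homotopic curves have the same sign. Now we \emph{assume that $M$ is simply connected}. Curves with the same genus and homology class are then homotopic.

For $\beta\in H_2(M,\Z)$ with $\omega(\beta)>0$, the Gopakumar-Vafa invariants are defined from the Gromov-Witten invariants by
\begin{equation}\label{gv}
\sum_g GW_{g,\beta}\,\lambda^{2g-2}=\sum_{k\beta'=\beta}\ \sum_g\frac{n_{g,\beta'}}{k}\Big(2\sin\frac{k\lambda}2\Big)^{2g-2}.
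\end{equation}
We use two local computations.
\begin{itemize}
\item An isolated regular embedded curve of genus $g$ contributes its sign times $(2\sin(\lambda/2))^{2g-2}$ to the left side, in its own class \cite{Pa,Zi}.
\item A sphere with a neighborhood biholomorphic to one of the zero section in $\mathcal O(-1)^{\oplus2}$ contributes $k^{-3}$ to the genus zero invariant of $k$ times its class \cite{AM,Vo}. We call such a sphere \emph{standard}.
\end{itemize}

\begin{theorem}\label{sharp}
Let $(M,\omega)$ be a closed simply connected symplectic six-manifold with $c_1=0$, and let $E>0$. Below, $\beta$ ranges over the classes with $0<\omega(\beta)\le E$.
\begin{itemize}
\item[(a)] There is a tame $J$ whose curves of area at most $E$ are embedded, disjoint and super-rigid, and which has exactly $|n_{g,\beta}|$ curves of genus $g$ and class $\beta$, for every $g$ and every primitive $\beta$. The same holds for every $\beta$ such that $n_{h,\beta'}=0$ for all $h$ whenever $k\beta'=\beta$ with $k\ge2$.
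\item[(b)] There is a tame $J$ with no non-constant holomorphic curve of area at most $E$ if and only if $GW_{g,\beta}=0$ for all $g$ and $\beta$.
\item[(c)] If $n_{0,\beta}\ge0$ for all $\beta$, then $J$ in (a) can be chosen to have exactly $n_{0,\beta}$ rational curves in every class $\beta$, all standard.
\end{itemize}
\end{theorem}

\begin{proof}
Take $J$ from Theorem \ref{minimal}. Its curves are disjoint, so every stable map of class $\beta$ has image a single curve, of class $\beta'$ with $k\beta'=\beta$.

We prove (a) by induction on the divisibility of $\beta$. The classes $\beta'$ with $k\ge2$ satisfy the same hypothesis as $\beta$. By induction they contain no curves. The first local computation and \eqref{gv} then show that $n_{g,\beta}$ is the signed number of curves of genus $g$ and class $\beta$. These curves all have the same sign, which proves (a).

If all $GW_{g,\beta}$ vanish, then so do all $n_{g,\beta}$, by \eqref{gv} and induction on divisibility. By (a), $\M(J,E)$ is empty. The converse in (b) is the invariance of $GW_{g,\beta}$.

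For (c) we add one operation to each stage of the proof of Theorem \ref{minimal}. Suppose that the spheres of area at most $E_1$ are standard, and that the cancellations up to $E_2=\frac32E_1\le E$ have been made. Let $E_1<\omega(\beta)\le E_2$. Every $\beta'$ with $k\beta'=\beta$ and $k\ge2$ has area less than $E_1$. By induction it contains exactly $n_{0,\beta'}$ spheres, all standard.

The genus zero part of \eqref{gv} reads $GW_{0,\beta}=\sum k^{-3}n_{0,\beta'}$. By the second local computation, the signed number of spheres of class $\beta$ is $n_{0,\beta}\ge0$. They have a common sign, so there are $n_{0,\beta}$ of them and they are positive. The operator $\db$ on $\mathcal O(-1)^{\oplus2}$ is positive and super-rigid. Proposition \ref{germ} therefore makes these spheres standard, without changing $\M(J,E_2)$. The later stages do not change $J$ near them.
\end{proof}

For primitive $\beta$ and generic tame $J$, the signed number of curves of genus $g$ and class $\beta$ is $n_{g,\beta}$. The properties in (a) persist under small perturbations of $J$ in such a class, by the same compactness and rescaling arguments. Thus $|n_{g,\beta}|$ is the least number of these curves that a generic tame almost complex structure can have.

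\end{document}
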